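\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\O{{\cal O}}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\e{\varepsilon}
\def\g{\gamma}
\def\l{\lambda}
\def\s{\sigma}
\def\gp{{\mathfrak p}}
\def\Disc{{\rm Disc}}
\def\Res{{\rm Res}}
\def\vol{{\rm vol}}
\def\ind{{\rm ind}}
\def\pf{\noindent{\em Proof.} }
\def\qed{\hfill$\Box$\medskip}

\title{Heights and discriminants on symmetric powers\\ of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an asymptotic formula of Manin--Peyre type for algebraic numbers
of large degree $n$, ordered by heights which mix the Mahler measure with
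the field discriminant, in a range of heights that does not shrink as $n$
grows. It rests on a bound for algebraic numbers of small discriminant
which saves a power of the height proportional to $n$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a number field of degree $n$ and absolute discriminant $D_K$.
The Weil restriction $R_{K/\Q}\P^1$ is a smooth projective toric variety.
The anticanonical height of a generator $\a$ of $K$ is $M(\a)^2$, where
$M$ is the Mahler measure. For this variety, Manin's conjecture
\cite{FMT} with Peyre's constant \cite{Pe} is Schanuel's theorem
\cite{Sch}, and a special case of the theorem of Batyrev and Tschinkel on
toric varieties \cite{BT}. The number of $\a\in K$ with $M(\a)\le H$ is
asymptotic to $c_KH^2$, where $c_K=D_K^{-1/2+o(1)}$.

We study what happens when the torus varies with $H$. The rational points
of all these varieties together are points of the stack
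$[(\P^1)^n/S_n]$. For $\a$ of degree $n$ put
$$
R(\a)=M(\a)^{n-1}D_{\Q(\a)}^{-1/2},\qquad\mbox{so that}\qquad
1\ll R(\a)\le M(\a)^{n-1}.
$$
Linnik's conjecture says that there are about $X$ fields with $D_K\le X$.
Summing the main terms $c_KH^2$, one is led to expect about $H^{n+1}/R$
numbers with $M(\a)\le H$ and $R(\a)\ge R$. This cannot be checked one
field at a time, since $c_KH^2$ is usually far smaller than $1$.
The natural heights for this question are
$$
H_\l(\a)=M(\a)^{n+1}R(\a)^{-\l}
=M(\a)^{n+1-\l(n-1)}D_{\Q(\a)}^{\l/2},\qquad 0\le\l\le1 .
$$
They are heights on the stack in the sense of \cite{ESZ,DY}. Let
$N_\l(B)$ be the number of $\a$ of degree $n$ with $H_\l(\a)\le B$.
The common generalization of the conjectures of Manin and Malle
\cite{Ya,ESZ,DY} suggests the following:

\medskip
{\em For $0\le\l<1$ one has $N_\l(B)=\Theta(\l)B(1+o(1))$ as
$B\to\infty$, where $\Theta(\l)$ is a product of local densities.}
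\medskip

The case $\l=0$ is a theorem of Masser and Vaaler \cite{MV}. As $\l\to1$
the statement approaches Linnik's conjecture; see also \cite{ST}. For
$\l>0$ one needs to know that $R(\a)\ge R$ holds with probability
$O(R^{-c})$ for some $c>\l$, and one needs this for $R$ as large as a
power $H^{\theta n}$. The sieve estimates of Bhargava, Shankar and Wang
\cite{BSW} and of Anderson et al.\ \cite{AGH} save a bounded power of $H$,
however large $n$ and $R$ are. The known bounds for the number of fields
\cite{Co,LT} help only when $\theta=1-o(1)$. These methods therefore stop
at $\l=O(1/n)$.

The archimedean part of the question is the problem of counting
polynomials with $|\Disc|\le H^{2n-2-2v}$. Beresnevich, Bernik and
G\"otze \cite{BBG} constructed $\gg H^{n+1-(n+2)v/n}$ of them. To our
knowledge, comparable upper bounds were known only for small $n$ or small
$v$.

In this paper we obtain savings proportional to $n$ in both problems.
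We regard the minimal polynomial of $\a$ as a curve on the surface
$\P^1_\Z$, so that $\log R(\a)$ becomes its total $\d$-invariant.

The first idea is that {\em irreducible} forms obey the expected upper
bound in any ideal of index up to $H^{\theta n}$, with a loss quadratic in
$\theta$. Either the small elements of the ideal are coprime, or they
share a small factor, and then one can count on that factor. This
dichotomy is modelled on Reider's theorem \cite{Re} and on Bernik's lemma
\cite{Be}. It disposes of all singularities that can be cut down to a
moderate size.

A single node with a huge residue field cannot be cut down. The second
idea is to pass the smallest possible curve through the node. On that
curve our form is divisible by the square of a large prime ideal. Such
forms are controlled by the $2$-torsion of a class group, which is small
on average.

Section 1 defines the local heights and the constant $\Theta(\l)$.

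Section 2 bounds the number of irreducible forms in an ideal.

Section 3 attaches ideals to singularities, at the finite and at the
infinite places.

Section 4 contains the average bound for $2$-torsion.

Sections 5 and 6 treat singular points of large and of nearly maximal norm.

Section 7 combines these results into the main theorem:

\medskip
{\em There are absolute constants $c>0$ and $n_0$ such that for every
$n\ge n_0$:

$1.$ for all $H,R\ge1$ there are $O_n(H^{n+1}R^{-c})$ algebraic numbers of
degree $n$ with $M(\a)\le H$ and $R(\a)\ge R$;

$2.$ for $0\le\l<c$ one has $N_\l(B)=\Theta(\l)B(1+o(1))$ as
$B\to\infty$.

\noindent
Moreover, for every $n\ge2$ and $H\ge2$, the number of $\a$ with
$M(\a)\le H$ and $R\le R(\a)<2R$, where $R=H^{\theta n}\ge1$, is
$O_{n,\e}(H^{n+1+\e}R^{-1+720\theta})$.}
\medskip

The last bound has the conjectured exponent of $R$ in the limit
$\theta\to0$. We also show that
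$O(H^{n+1-v+720v^2/n+\e})$ irreducible polynomials have
$|\Disc|\le H^{2n-2-2v}$. For $n\to\infty$ and $v=o(n)$ this saving is
asymptotically equal to the one in the lower bound of \cite{BBG}.

These results fall short of the full conjecture. The proof gives
$c=10^{-7}$ and $n_0=10^8$, with no attempt at optimization, whereas every
$c<1$ should be admissible. They do not improve the known bounds in
Linnik's problem.

\section{Heights and Tamagawa numbers}

Fix $n\ge2$. Let $V_k$ be the lattice of integral binary forms of degree
$k$. We write $g(t)=g(t,1)$ and denote by $|g|$ the largest absolute value
of a coefficient. All forms will have degree $O(n)$, and implied constants
depend only on $n$ and $\e$. Thus $|gh|\asymp|g||h|$ and
$M(g)\asymp|g|$. ``Irreducible'' means irreducible over $\Q$. The parameter
$H$ is assumed to be large, and
$$
A=n\log H .
$$

A primitive form $f=f_0x^k+\dots+f_ky^k$ defines a subscheme
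$Z_f\subset\P^1_\Z$ which is finite and flat over $\Z$. If $f$ is
irreducible with root $\a$, its coordinate ring $\O_f$ is an order in
$\Q(\a)$ of discriminant $\Disc(f)$, with basis \cite{W1}
\begin{equation}
1,\qquad \omega_i=f_0\a^i+f_1\a^{i-1}+\dots+f_i\quad(1\le i\le k-1).
\label{basis}
\end{equation}
We denote by $\ind(f)$ its index in the maximal order.

\begin{dfn}
{\rm Let $f$ be a form of degree $n$ with $\Disc(f)\ne0$. If $f$ is real,
put $R_\infty(f)=M(f)^{n-1}|\Disc(f)|^{-1/2}$. If $f$ is primitive over
$\Z_p$ and defines the \'etale algebra $E$, put
$R_p(f)=|{\rm disc}(E)/\Disc(f)|_p^{1/2}$.}
\end{dfn}

One has $R_\infty\gg1$ and $R_p\ge1$. If $f$ is the primitive minimal form
of $\a$, then
$$
R(\a)=R_\infty(f)\,\ind(f),\qquad \ind(f)=\prod_pR_p(f).
$$

\begin{dfn}
{\rm The {\em Tamagawa number} of the height $H_\l$ is
$$
\Theta(\l)=\frac n2\int_{M(f)\le1}R_\infty(f)^\l\,df\;
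\prod_p\int_{f\ {\rm primitive}}R_p(f)^\l\,df ,
$$
where the measures on $V_n\otimes\R$ and $V_n\otimes\Z_p$ are normalized by
the lattice $V_n$.}
\end{dfn}

\begin{rem}
{\rm Call a form $g$ {\em normalized} if its first coefficient satisfies
$|g_0|\gg|g|$. The roots of $g(t)$ are then $O(1)$. Any form of degree
$\le n$ becomes normalized after one of the substitutions
$y\mapsto y+jx$, $0\le j\le n$. These preserve $\Disc$ and $\ind$, and
change $|g|$ and $R_\infty$ by bounded factors.}
\label{normal}
\end{rem}

\begin{lem}
Let $b$ be primitive and irreducible with $|b|\ll H$, and let $N\ge1$. The
forms $g\in V_j$ with $|g|\ll H$ and $|\Res(b,g)|=N$ lie in $O(H^\e)$
classes modulo $b$.
\label{res}
\end{lem}

\pf This is clear for $b=\pm y$. Otherwise let $\b$ be a root of $b$. The
class of $g$ is determined by the algebraic integer $b_0^jg(\b)$. Its
conjugates are at most $H^{O(1)}$, and its norm is nonzero and given up to
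sign. By the divisor bound it generates one of $O(H^\e)$ ideals. There are
$O((\log H)^n)$ ways to fix the absolute values of its conjugates up to a
factor $2$. Two numbers with the same data differ by a unit whose
conjugates are at most $2$, and there are $O(1)$ such units. \qed

\section{Weighted ideals}

For a lattice $L$ with a norm on $L\otimes\R$, let $\theta(L)$ be the
logarithm of the covolume of $L$ divided by the volume of the unit ball.
We use the following standard facts \cite{Ca}.

\begin{prop}
Let $L$ be a normed lattice of rank $r=O(n)$, and let $L(X)$ be the set of
its elements of norm at most $X$.

{\rm (i)} $\#L(X)\gg X^re^{-\theta(L)}$. If $L(O(X))$ spans
$L\otimes\Q$, then also $\#L(X)\ll X^re^{-\theta(L)}$.

{\rm (ii)} Any $r$ independent elements of $L(X)$ span a sublattice of
index $\ll X^re^{-\theta(L)}$.

{\rm (iii)} If $L'\subset L$ is primitive and $L/L'$ has the quotient
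norm, then $\theta(L)=\theta(L')+\theta(L/L')+O(1)$.

{\rm (iv)} $\#L(1)\asymp e^{-\theta(L)}\#L^*(1)$, where $L^*$ is the dual
normed lattice.
\label{gn}
\end{prop}

\begin{dfn}
{\rm A {\em weighted ideal} $J$ consists of an ideal sheaf
${\cal I}\subset\O_{\P^1_\Z}$ with finite quotient and a norm $\|\cdot\|$
on $\R[t]$ such that $|g|\ll\|g\|$ and $\|tg\|\ll\|g\|$ in degrees $O(n)$.
We give $J_k=H^0({\cal I}(k))\subset V_k$ this norm, and put
$\ell_k(J)=\theta(J_k)$. The {\em colength} of $J$ is
$\ell(J)=\ell_n(J)$.}
\end{dfn}

Clearly $V_jJ_k\subset J_{j+k}$ and $\|ug\|\ll|u|\,\|g\|$. For a primitive
form $b$, the sheaf $({\cal I}:b)$ and the norm $\|bu\|/|b|$ define a
weighted ideal $(J:b)$, and $\ell_k(J:b)\le\ell_k(J)+O(1)$.

\begin{lem}
For $k\le k'$ one has
$$
-O(1)\le \ell_{k'}(J)-\ell_k(J)\le\frac{k'-k}{k'+1}\,\ell_{k'}(J)+O(1).
$$
\label{concave}
\end{lem}

\pf It suffices to write $\ell_k=d_0+\dots+d_k+O(1)$ with
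$-O(1)\le d_{j+1}\le d_j+O(1)$. We do this place by place.

To compute the $p$-part of $[V_k:J_k]$ we may extend scalars to an
unramified extension $W$ of $\Z_p$ and change coordinates, so that the
support of $\O/{\cal I}$ misses infinity. Then $J_k$ consists of the
polynomials of degree $\le k$ in an ideal of $W[t]$. Their coefficients of
$t^k$ form an ideal of $W$ which increases with $k$. So the contribution
of $p$ to $d_k$ is nonnegative and nonincreasing.

At the real place, let $s_k\ll1$ be the largest coefficient of $t^k$ in the
unit ball of $V_k\otimes\R$. The volume of this ball is
$\asymp s_0\cdots s_k$, and multiplication by $t$ shows that
$s_{k+1}\gg s_k$. \qed

\begin{theo}
Let $J$ be a weighted ideal of colength $\ell$. The number of irreducible
$f\in J_n$ with $\|f\|\ll H$ is
$$
\ll H^{n+1+\e}\exp\left(-\ell+20\,\ell^2/A\right).
$$
If $\ell\le\frac13\log H$, it is $\ll H^{n+1}e^{-\ell}$.
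\label{ideal}
\end{theo}

\pf We may assume that $\ell\le A/20$ and that there is at least one such
form $f$. Put $n'=\lfloor n/2\rfloor$ and
${\cal B}=J_{n'}(H^{1/2})$. By \ref{gn}(i) and \ref{concave},
$\#{\cal B}\gg H^{(n'+1)/2}e^{-\ell}$, so ${\cal B}\ne\{0\}$. Let $b$ be
the primitive greatest common divisor of the forms in ${\cal B}$, and put
$k=\deg b$, $T=|b|$. Then $\#{\cal B}\ll(H^{1/2}/T)^{n'-k+1}$, whence
$H^{k/2}T^{n'-k+1}\ll e^\ell$. It follows that
\begin{equation}
k\le\frac{2\ell+O(1)}{\log H},\qquad \log T\le\frac{4\ell}n+O(1).
\label{small}
\end{equation}

Write $b=b_1\cdots b_s$ with $b_i$ primitive and irreducible of degree
$k_i$; repetitions are allowed. Let $L_i^{(j)}$ be the lattice of forms in
$J_j$ divisible by $b_1\cdots b_i$. Filtering $J_n$ by the $L_i^{(n)}$ and
taking differences, we see that the number to be estimated is at most
$N_1\cdots N_sN'$. Here $N_i$ is the number of classes of
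$L_{i-1}^{(n)}(O(H))$ modulo $L_i^{(n)}$, and $N'=\#L_s^{(n)}(O(H))$.

The forms $g/b$ with $g\in{\cal B}$ have degree $n'-k$ and no common
factor. Hence their monomial multiples of degree $n-k$ span
$V_{n-k}\otimes\Q$. By \ref{gn}(i),
$$
N'\ll H^{n-k+1}\exp(-\theta(L_s^{(n)})).
$$
If $\ell\le\frac13\log H$, then $k=0$ and the proof is complete.

To bound $N_i$, consider the lattice
$\Lambda_i=L_{i-1}^{(n+k)}/L_i^{(n+k)}$ of rank $k_i$. Let
$g=b_1\cdots b_{i-1}u\in L_{i-1}^{(n)}$ with $b_i\nmid u$. Multiply $g$ by
the $k_i$ monomials of degree $k_i-1$, and by a fixed monomial prime to
$b_i$ so as to reach degree $n+k$. This gives independent elements of
$\Lambda_i$. The index of their span is a fixed multiple of
$|\Res(b_i,u)|$. By \ref{gn}(ii) it is a positive integer
$\ll\|g\|^{k_i}e^{-\theta(\Lambda_i)}$. So Lemma \ref{res} gives
$N_i\ll1+H^{k_i+\e}e^{-\theta(\Lambda_i)}$.

The same construction applies to $b_1\cdots b_{i-1}f$, which has norm
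$\ll TH$, because $b_i\nmid f$. It gives
$1\ll(TH)^{k_i}e^{-\theta(\Lambda_i)}$. Therefore
$N_i\ll H^\e(TH)^{k_i}e^{-\theta(\Lambda_i)}$, and by \ref{gn}(iii)
$$
N_1\cdots N_sN'\ll H^{n+1+\e}\,T^k
\exp\left(-\ell_{n+k}(J)+\theta(L_s^{(n+k)})-\theta(L_s^{(n)})\right).
$$
Now $\ell_{n+k}(J)\ge\ell-O(1)$ and
$\theta(L_s^{(j)})=\ell_{j-k}(J:b)+(j-k+1)\log T$. By \ref{concave}, applied
to $(J:b)$, the bound is
$\ll H^{n+1+\e}e^{-\ell}\,T^{2k}e^{k\ell/n}$. Finally, (\ref{small}) gives
$T^{2k}e^{k\ell/n}\ll\exp(18\,\ell^2/A)$. \qed

\section{Clusters of singular points}

By a {\em point} we mean a closed point of $\P^1_\Z$ or a point infinitely
near to one. Let $\kappa(x)$ be its residue field and $Nx=\#\kappa(x)$. For
a primitive irreducible $f\in V_n$, let $\mu_x(f)\le n$ be the multiplicity
at $x$ of the strict transform of $Z_f$. We call $x$ {\em singular} if
$\mu_x(f)\ge2$.

Blowing up a point of multiplicity $\mu$ enlarges the coordinate ring of
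the curve by $R^1\pi_*\O(\mu E)$, which has order $Nx^{\mu(\mu-1)/2}$.
This gives Noether's formula
\begin{equation}
\log\ind(f)=\sum_x\binom{\mu_x(f)}2\log Nx .
\label{noether}
\end{equation}

\begin{dfn}
{\rm A {\em finite cluster} of $f$ is a set ${\cal K}$ of singular points
of $f$, closed under taking predecessors, together with weights $\nu_x$.
We require $\nu_x=\mu_x(f)$ if $x$ has a successor in ${\cal K}$, and
$2\le\nu_x\le\mu_x(f)$ otherwise. Put
$$
\d({\cal K})=\sum_{x\in{\cal K}}\binom{\nu_x}2\log Nx,\qquad
\s({\cal K})=\sum_{x\in{\cal K}}\nu_x\log Nx\le2\d({\cal K}).
$$
Let $\pi$ be the blow-up of the points of ${\cal K}$, let $E_x$ be the total
transforms of the exceptional curves, and put
${\cal I}_{\cal K}=\pi_*\O(-\sum\nu_xE_x)$.}
\end{dfn}

The multiplicities of a curve, and hence the weights of a cluster, satisfy
the proximity inequalities
\begin{equation}
\nu_x\ge\sum_{y\ {\rm proximate\ to}\ x}[\kappa(y):\kappa(x)]\,\nu_y .
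\label{prox}
\end{equation}
The immediate successors of $x$ are among the points proximate to it.

\begin{theo} {\rm (Hoskin--Deligne; see \cite{Li1,Li2})}
For weights satisfying $(\ref{prox})$, the quotient
$\O/{\cal I}_{\cal K}$ has order $\prod_xNx^{\nu_x(\nu_x+1)/2}$.
\end{theo}

The form $f$ is a section of ${\cal I}_{\cal K}(n)$. The map
$V_n\to H^0(Z_f,\O(n))$ is onto, and $Z_f$ is affine. So $V_n$ surjects
onto $\O/{\cal I}_{\cal K}$, and
\begin{equation}
\log\,[V_n:H^0({\cal I}_{\cal K}(n))]=\d({\cal K})+\s({\cal K}).
\label{hd}
\end{equation}

\begin{lem}
The sum of $e^{-\s({\cal K})-\e\d({\cal K})}$ over all weighted sets
${\cal K}$ which are finite clusters of some form of degree $n$ is $O(1)$.
\label{sumfin}
\end{lem}

\pf Fix a point $x$ with $Nx=q$. Consider the weighted trees of points of
depth $\le h$, rooted at $x$, which satisfy (\ref{prox}) and have
$\nu_x=\nu$. Let $w_\nu(h)$ be the supremum over $x$ of the sum of
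$\prod_{y\ne x}Ny^{-2}$ over these trees.

By (\ref{prox}), either $x$ has a single immediate successor, which is
rational and of weight $\nu$, or all its successors have smaller weight.
We have $(q+1)/q^2\le3/4$, and $\sum Ny^{-2}\ll1$ over the closed points of
$\P^1_{\kappa(x)}$. Hence
$$
w_\nu(h)\le\frac34\,w_\nu(h-1)+
\exp\Bigl(O\Bigl(\sum_{\nu'<\nu}w_{\nu'}(h-1)\Bigr)\Bigr).
$$
By induction on $\nu\le n$, the numbers $w_\nu(h)$ are bounded. So the sum
in question is at most $\prod_x(1+O(Nx^{-2-\e}))$, taken over the closed
points of $\P^1_\Z$. This product converges. \qed

\begin{lem}
Let $0<s\le\log\ind(f)$, and suppose that every singular closed point of
$f$ has $\log Nx\le s$. Then $f$ has a finite cluster with
$s\le\d({\cal K})\le3s$.
\label{trunc}
\end{lem}

\pf Order the singular points so that predecessors come first. Introduce
them one at a time with weight $2$, and raise the weight by steps of $1$
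up to $\mu_x(f)$ before going on. By (\ref{noether}), $\d$ eventually
reaches $\log\ind(f)$.

A new closed point adds at most $s$. A new immediate successor of $x$ adds
at most $\frac12\mu_x\log Nx$ by (\ref{prox}), which is at most the current
value of $\d$. Raising a weight $\nu\ge2$ adds $\nu\log Nx$, which is at
most twice the current value. Stop as soon as $\d\ge s$. \qed

We now carry out the same construction at the infinite place. For distinct
complex numbers $z_1,\dots,z_n$ put $r_i=\min_{j\ne i}|z_i-z_j|$.

\begin{dfn}
{\rm An {\em infinite cluster} is a tuple $z=(z_1,\dots,z_n)$ of distinct
points in a disc of large radius depending only on $n$, such that
$z_i\in2^{-a_i}\Z[\sqrt{-1}]$, where $a_i$ is the largest integer with
$2^{-a_i}\ge r_i/24$. Put
$$
\d(z)=-\sum_{i<j}\log|z_i-z_j|,\qquad
\s(z)=-\sum_i\log r_i\le2\d(z)+O(1),
$$
$$
\|g\|_z=\max\Bigl(|g|,\ \max_i\frac{|g(z_i)|}{r_i\prod_{j\ne i}|z_i-z_j|}\Bigr).
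$$}
\end{dfn}

\begin{lem}
{\rm (i)} Let $B$ be the unit ball of $\|\cdot\|_z$ in $V_n\otimes\R$. Then
$$
\d(z)+\s(z)-O(1)\le-\log\vol(B)\le2\d(z)+2\s(z)+O(1).
$$

{\rm (ii)} $\sum_ze^{-\s(z)-\e\d(z)}\ll1$.

{\rm (iii)} Let $f\in V_n$ be normalized and irreducible, and let
$0\le s\le\log R_\infty(f)+O(1)$. Then there is an infinite cluster $z$ with
$\d(z)=s+O(1)$ and $\|f\|_z\ll|f|$.
\label{arch}
\end{lem}

\pf (i) Let $B_\C$ be the complex unit ball. Take as coordinates the
coefficient of $t^n$ and the values $g(z_i)$. By Lagrange interpolation,
the bounds on these coordinates imply $|g|\ll1$. The Jacobian is a
Vandermonde determinant, so $\vol(B_\C)\asymp e^{-2\d-2\s}$. Since
$B+\sqrt{-1}B\subset2B_\C$, we have $\vol(B)^2\ll\vol(B_\C)$. Since $B$ is a
central section of the bounded symmetric convex body $B_\C$, we have
$\vol(B_\C)\ll\vol(B)$.

(ii) It suffices to show that $O(e^ss^n)$ clusters have $\s(z)\le s$, for
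$s\ge1$. Fix the integers $a_i$, and a map $i\mapsto j(i)$ with
$|z_i-z_{j(i)}|=r_i$. There are $O(s^n)$ choices. Since
$r_{j(i)}\le r_i$, the $r_i$ are constant along each cycle of this map.
Select one index $i$ on each cycle. For it there are
$\ll(r_ir_{j(i)})^{-1}$ choices of $z_i$. For any other index there are
$O(1)$ choices of $z_i$ once $z_{j(i)}$ is known. As all $r_i\ll1$, the
total is $\ll e^s$.

(iii) Let $\a_i$ be the roots of $f$, and let $0<\rho\le1$. Choose points
$w_i$ with $|w_i-\a_i|\le\rho$ and mutual distances at least $\rho/n$. Move
$w_i$ to a nearest point $z_i$ of the dyadic grid whose mesh lies in
$(r_i(w)/20,r_i(w)/10]$. Then $z$ is an infinite cluster, and
$$
|z_i-z_j|\asymp\max(\rho,|\a_i-\a_j|),\qquad |z_i-\a_i|\ll r_i .
$$
So $|z_i-\a_j|\ll|z_i-z_j|$ for $j\ne i$, and $\|f\|_z\ll|f|$. Up to $O(1)$,
$\d(z)$ equals $-\sum_{i<j}\log\max(\rho,|\a_i-\a_j|)$. This is a
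continuous function of $\rho$. It is $O(1)$ at $\rho=1$, and it is
$\log R_\infty(f)+O(1)$ for small $\rho$. \qed

Let ${\cal J}$ be the family of weighted ideals
$J=({\cal I}_{\cal K},\|\cdot\|_z)$, indexed by the pairs of a finite
cluster (possibly empty) and an infinite cluster. Put
$\d(J)=\d({\cal K})+\d(z)$ and $\s(J)=\s({\cal K})+\s(z)$. From (\ref{hd}),
\ref{sumfin} and \ref{arch} we obtain:

\begin{coro}
For $J\in{\cal J}$ one has $\d(J)+\s(J)-O(1)\le\ell(J)\le6\d(J)+O(1)$.
Moreover, $\sum_{J\in{\cal J}}e^{-\s(J)-\e\d(J)}\ll1$.
\label{family}
\end{coro}

\section{Symmetric pencils and class groups}

Ideal classes of order two correspond to pencils of symmetric matrices
\cite{W2}. Precise counts of such pencils with irreducible determinant are
given in \cite{BGW,HSV}. We need only an upper bound, but it must include
reducible determinants, so we give a proof.

\begin{theo}
Let $k\ge3$ be odd. Consider the pairs $(G_0,G_1)$ of symmetric integral
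$k\times k$ matrices for which the form $\det(yG_0-xG_1)$ has nonzero
discriminant and coefficients at most $T$. They form
$O(T^{k+1+\e})$ orbits under ${\rm GL}_k(\Z)$.
\label{pencils}
\end{theo}

\pf We first show that the ${\rm SL}_k(\R)$-orbit of such a pair contains a
pair with entries $\ll T^{1/k}$. Call a real pair minimal if it has the
least Euclidean norm in its orbit. The minimal pairs form a closed cone,
which meets every orbit closure.

Suppose that the determinant of a pair vanishes identically. By Kronecker's
theory of singular pencils there are subspaces $U,W$, orthogonal for both
forms, with $\dim U+\dim W>k$. Passing to $U\cap W$ and $U+W$, we may
assume $U\subset W$. Expand $U$ by a factor $\tau$ and contract a complement
of $W$ by the same factor. This keeps the entries bounded as
$\tau\to\infty$, and has determinant tending to infinity. After rescaling
we find $0$ in the orbit closure. So a nonzero minimal pair has nonzero
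determinant, and the claim follows by compactness and homogeneity.

Thus $\Z^k$ has a Euclidean metric of covolume $1$ in which both forms have
norm $\ll T^{1/k}$. Take a reduced basis $e_1,\dots,e_k$, with lengths
$s_1\le\dots\le s_k$ and $\prod s_a\asymp1$. Replacing each $e_b$ by
$e_b+\sum_{a<b}n_{ab}e_a$ with $|n_{ab}|\le s_b/s_a$ gives at least
$\prod_{a<b}s_b/s_a$ bases of comparable lengths. Choose integers
$x_1\le\dots\le x_k$ with $2^{x_a}\asymp T^{1/2k}s_a$, such that in all
these bases the $(a,b)$ entries are at most $2^{x_a+x_b}$. Then
$\sum x_a=\frac12\log_2T+O(1)$. A pair has at most $2^k$ automorphisms.
Hence the number of orbits with given $(x_a)$ is $\ll2^\Phi$, where
$$
\Phi=2\sum_{a\le b}\max(0,x_a+x_b)-\sum_{a<b}(x_b-x_a).
$$

For $1\le a<k/2$ we must have $x_a+x_{k-a}\ge0$. Otherwise both matrices
have a zero block of size $a\times(k-a)$, and the determinant is divisible
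by the square of an $a\times a$ minor. For $t>0$ let $n_+(t)$ and $n_-(t)$
be the numbers of $a$ with $x_a>t$ and with $x_a<-t$, and put
$d=n_+-n_-$. The constraints say that $d\ge1$ whenever $n_++n_->0$. So
$d^2+n_++n_-\le(k+1)d$.

Since $|x+x'|-|x-x'|=2\,{\rm sgn}(xx')\min(|x|,|x'|)$, we have
$$
\Phi-(k+1)\sum_ax_a=\sum_{a\le b}|x_a+x_b|-\sum_{a<b}|x_a-x_b|
=\int_0^\infty(d^2+n_++n_-)\,dt .
$$
Also $\int_0^\infty d\,dt=\sum x_a$. It follows that
$\Phi\le2(k+1)\sum x_a$, that is, $2^\Phi\ll T^{k+1}$. Finally
$\max|x_a|\le\sum x_a$, so there are $O((\log2T)^k)$ vectors $(x_a)$. \qed

For an irreducible form $b$, let $h_2(b)$ be the order of the $2$-torsion
in the class group of the field that it defines.

\begin{coro}
For $1\le k\le n$, the sum of $h_2(b)$ over the primitive irreducible
$b\in V_k$ with $|b|\le T$ is $\ll T^{k+2+\e}$.
\label{tors}
\end{coro}

\pf Assume $k\ge2$. Let $\tilde b$ be whichever of $b$ and $yb$ has odd
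degree $k'$, and put $Z=Z_{\tilde b}$. The finite group ${\rm Pic}(Z)$
surjects onto the class group, so $h_2(b)\le\#{\rm Pic}(Z)[2]$.

For ${\cal L}\in{\rm Pic}(Z)[2]$ put ${\cal M}={\cal L}((k'-3)/2)$. Then
${\cal M}\otimes{\cal M}(1)$ is isomorphic to the dualizing sheaf
$\O_Z(k'-2)$, so $H^0({\cal M}(1))$ is dual to $H^0({\cal M})$.
Multiplication by $x$ and by $y$ gives two symmetric forms $G_0,G_1$ on
$H^0({\cal M})$. The cokernel of $yG_0-xG_1$ on $\P^1_\Z$ is ${\cal M}(1)$,
and its determinant is $\pm\tilde b$; this is the construction of
\cite{W2}. So the orbit determines $\pm\tilde b$ and ${\cal L}$, and
\ref{pencils} applies. \qed

\section{Singular points of large norm}

\begin{theo}
Let $0\le Q\le A$. The number of primitive irreducible $f\in V_n$ with
$|f|\ll H$ having a singular closed point $x$ with $Q\le\log Nx\le Q+1$ is
$$
\ll H^{n+8}\left(e^{-Q}+e^{-(\sqrt A-\sqrt Q)^2}\right).
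$$
\label{node}
\end{theo}

The proof occupies this section. Let $p$ be the residue characteristic of
$x$ and put $q=Nx$. We may assume that $q<H^{n-1}$, since otherwise the
bound is trivial.

Suppose first that $p\le H$. The reduction of $f$ modulo $p$ is divisible
by the square of the form defining $x$. For given $x$ this leaves
$\ll H^{n+1}/q^2$ forms. There are $\ll He^Q$ such points, so this case
contributes $\ll H^{n+2}e^{-Q}$. From now on $p>H$.

\begin{dfn}
{\rm Let $u=u(x)\ge0$ be the largest integer such that no nonzero
$g\in V_u$ with $|g|\le H^{u/n}$ vanishes at $x$.}
\end{dfn}

By the box principle,
\begin{equation}
H^{u(u+1)/n}\le q,
\label{box}
\end{equation}
and so $u\le n-2$. For $X\gg1$ we also have
\begin{equation}
\#\{g\in V_j:\ |g|\ll X,\ g(x)=0\}\ll
X^{j+1}\min(X,H^{u/n})^{-\min(j,u)-1}.
\label{sparse}
\end{equation}
Indeed, one of the two coordinates does not vanish at $x$. Let $w$ be its
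power of degree $j-\min(j,u)$. By the definition of $u$, two forms that
vanish at $x$ cannot differ by $wg'$ with $0<|g'|\le H^{u/n}$.

By the maximality of $u$, some nonzero form of degree $u+1$ with
coefficients at most $H^{(u+1)/n}<p$ vanishes at $x$. So does one of its
primitive irreducible factors $b$. Thus
$$
k=\deg b\le u+1<n,\qquad T=|b|\ll H^{(u+1)/n}.
$$
We fix $u$, $k$ and $b$, and count the pairs $(x,f)$ that lead to them. By
\ref{normal} we may assume that $b$ is normalized; this does not affect
(\ref{sparse}). Note that $\Res(b,f)\ne0$, that
$|\Res(b,f)|\ll H^kT^n$, and that $p\nmid2b_0$.

\begin{prop}
The number of pairs $(x,\,f\bmod b)$ with $p\nmid\Disc(b)$ is
$$
\ll h_2(b)\,H^{k+1+\e}\,T^{n-k+1}e^{-Q}.
$$
\label{classes}
\end{prop}

\pf Let $\b$ be a root of $b$ and $F=\Q(\b)$. The class of $f$ is
determined by $f(\b)$. Let $S$ be the set of primes dividing
$2b_0\Disc(b)$. Away from $S$ the rings $\Z[\b]$, $\O_b$ and $\O_F$
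coincide. So $x$ corresponds to a prime $\gp$ of $F$ of norm $q$, and
$\gp^2$ divides $f(\b)$.

Give $F\otimes\R$ the maximum norm in the basis $1,\b,\dots,\b^{k-1}$, and
let ${\cal A}$ be the unit ball. Since $b/b_0$ has bounded coefficients,
${\cal A}\cdot{\cal A}\subset O(1){\cal A}$.

\medskip
{\em Step 1: sorting by local data.} We attach to $(x,f)$ the following
data.

(a) A power $Y$ of $2$ with $Y\le|\Res(b,f)|<2Y$, and the $S$-part
$r=\prod_{l\in S}r_l$ of $|\Res(b,f)|$. There are $O(H^\e)$ choices.

(b) For each $l\in S$, the coset $f(\b)G_l$, where $G_l$ is the group of
squares of units of $\O_l=\O_b\otimes\Z_l$. The image of $V_n\otimes\Z_l$ in
$F\otimes\Q_l$ is $H^0(Z_b,\O(n))\otimes\Z_l$. This is a free
$\O_l$-module of rank one, in which $f(\b)\O_l$ has index $r_l$. The group
$G_l$ has relative measure at least $8^{-k}$ in $\O_l$; for $l=2$ it
contains $1+8\O_l$. So there are at most $8^kr_l$ cosets, and $O(H^\e r)$
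choices in all.

(c) The integral ideal $f(\b)\gp^{-2}$ of $\O_F[1/S]$. Its norm is
$\ll Y/(re^{2Q})$, so there are $O(H^\e Y/(re^{2Q}))$ choices.

(d) An archimedean datum. Fix a small $\rho>0$ depending only on $n$. The
sets $f(\b)(1+\rho{\cal A})$ have volume $\asymp Y/T^n$ and lie in
$O(H){\cal A}$. Choose a maximal disjoint family of them. It has
$O(H^kT^n/Y)$ members. Attach to $f$ a member that meets
$f(\b)(1+\rho{\cal A})$.

Altogether there are $O(H^{k+\e}T^ne^{-2Q})$ sets of data. The data and
$f(\b)$ determine $x$.

\medskip
{\em Step 2: extracting a square root.} Let $(x,f)$ and $(x',f')$ have the
same data, and put $\g=f'(\b)/f(\b)$. Then $\g\in G_l$ for $l\in S$, and
$(\g)=(\gp'/\gp)^2$. In $F\otimes\R$ the element $\g$ is within $O(\rho)$
of $1$. By the binomial series it has a square root there which is close
to $1$.

The elements of $F^*/F^{*2}$ with even valuations everywhere form a group
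of order at most $2^kh_2(b)$. Subdivide the pairs accordingly, so that all
the ratios $\g$ are squares in $F$. At each place in $S\cup\{\infty\}$, a
global square root of $\g$ differs from the local one found above by one of
at most $2^k$ square roots of unity. Subdivide again according to these,
using a fixed base pair. This costs a factor $O(H^\e)$.

Now fix a pair $(x,f)$ in one of the resulting parts. Every pair in that
part has $f'(\b)=\xi^2f(\b)$ with
$$
\xi\in\Lambda\cap O(1){\cal A},\qquad\Lambda=\gp^{-1}\O_b .
$$

\medskip
{\em Step 3: duality.} By (\ref{basis}), $\Lambda$ has covolume
$|b_0|^{k-1}/q$. Let $\langle\xi,\eta\rangle$ be the coefficient of
$\b^{k-1}$ in $\xi\eta$. In the basis $\b^i$ this pairing has bounded
entries and determinant $\pm1$, so the dual norm is comparable to the
given one.

Put $\omega_0=b_0$. Then $\langle\omega_i,\b^j\rangle$ equals $b_0$ for
$i+j=k-1$ and $0$ otherwise, where $0\le i,j<k$. So the dual of $\O_b$ is
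contained in $b_0^{-1}V_{k-1}(\b)$. At $p$ the ring $\Z_p[\b]$ is
self-dual, and the dual of $\gp^{-1}$ is $\gp$. Hence every element of
$\Lambda^*\cap O(1){\cal A}$ has the form $g(\b)/b_0$ with
$$
g\in V_{k-1},\qquad|g|\ll T,\qquad g(x)=0 .
$$
Since $k-1\le u$ and $T\ll H^{(u+1)/n}$, (\ref{sparse}) shows that there
are $O(H)$ such forms $g$. By \ref{gn}(iv) there are $O(He^QT^{1-k})$
elements $\xi$. Multiplying the counts from the three steps gives the
proposition. \qed

\noindent{\em Proof of Theorem \ref{node}.} Put $v=\min(u,n-u-1)$. Two
forms with the same $x$ and the same class modulo $b$ differ by $bg$, where
$g\in V_{n-k}$ and $|g|\ll H/T$. Moreover $bg$ lies in the square of the
maximal ideal at $x$. If $\mu_x(b)=1$, it follows that $g(x)=0$. In that
case (\ref{sparse}) leaves
$$
\ll(H/T)^{n-k+1}H^{-v^2/n}
$$
possibilities. If $p\nmid\Disc(b)$, then $\mu_x(b)=1$. So by \ref{classes}
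the number of such $f$ belonging to $b$ is
\begin{equation}
\ll h_2(b)\,H^{n+2+\e}e^{-Q}H^{-v^2/n}.
\label{perb}
\end{equation}

If $p\mid\Disc(b)$, there are only $O(H^\e)$ points $x$ for given $b$. The
resultant is divisible by $q^{2\mu_x(b)}$. By \ref{res} there are
$\ll H^{k+\e}T^nq^{-2\mu_x(b)}$ classes modulo $b$. From (\ref{box}) we have
$T^{k-1}\ll q$ and $H^{v^2/n}\le q$. So (\ref{perb}) holds here too; when
$\mu_x(b)\ge2$ one uses the trivial bound $(H/T)^{n-k+1}$ for $g$.

By \ref{tors}, the sum of $h_2(b)$ over our forms $b$ is
$\ll H^{(u+1)(u+3)/n+\e}\le H^{u^2/n+4+\e}$. So the total is
$$
\ll H^{n+6+\e}e^{-Q}H^{(u^2-v^2)/n}.
$$
If $v=u$, this is the first term of the theorem. Otherwise
$(u^2-v^2)/n\le2u-n+1$, and (\ref{box}) gives $H^u\ll e^{\sqrt{AQ}}$. This
yields the second term. \qed

\section{Fields of small discriminant}

Theorem \ref{node} saves nothing when $Q$ is close to $A$. In that range
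the field has small discriminant. Following an idea of Couveignes
\cite{Co}, we then describe $\a$ by small equations.

\begin{theo}
Let $n\ge32$ and $X\ge1$. The number of $\a$ of degree $n$ with
$M(\a)\ll H$ and $D_{\Q(\a)}\le X$ is $\ll H^{3n/8}X^{156}$.
\label{smalldisc}
\end{theo}

\pf Let $K=\Q(\a)$. A nonzero element of the inverse different has norm at
least $1/X$ in absolute value, so it has a conjugate of size at least
$X^{-1/n}$. By transference, $\O_K$ has $n$ independent elements whose
conjugates are all $\ll X^{1/n}$; compare \cite{BST}.

Put $e_1=\lfloor n/16\rfloor-1$ and $e_2=\lceil n/8\rceil-1$. Consider the
condition on $\b\in K$ that the numbers $\a^i\b^j$ with $0\le i\le e_1$ and
$0\le j\le15$ be linearly independent over $\Q$. It is a Zariski open
condition of bounded degree, and it holds for $\b=\a^{e_1+1}$. Hence it
holds for some $\b\in\O_K$ with all conjugates $\ll X^{1/n}$.

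Let $(e,d)$ be either $(e_1,63)$ or $(e_2,15)$. In both cases
$N=(e+1)(d+1)\ge2n$. Consider the integral polynomials $P$ of bidegree at
most $(e,d)$ with coefficients in $[0,Y]$. The values $P(\a,\b)$ lie in the
fractional ideal $(1,\a)^e$, of norm $|f_0|^{-e}$. Under an embedding
$\tau$ they have size $\ll Y\max(1,|\tau\a|)^eX^{d/n}$. This box can be cut
into $O(Y^nH^eX^d)$ pieces in which all differences have norm less than
$|f_0|^{-e}$. So there is a nonzero $P$ vanishing at $(\a,\b)$ with
coefficients at most $Y$, where $Y^{N-n}\asymp H^eX^d$. It lies in a set of
$O(Y^N)=O(H^{2e}X^{2d})$ polynomials which does not depend on $\a$.

Call the two resulting polynomials $P_1$ and $P_2$. By the choice of $\b$,
an irreducible factor of $P_1$ that vanishes at $(\a,\b)$ has degree at
least $16$ in the second variable. It is therefore prime to $P_2$. By
B\'ezout's theorem, the pair $(P_1,P_2)$ leaves $O(1)$ possibilities for
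$\a$. It remains to note that $e_1+e_2\le3n/16$. \qed

\section{Main theorem}

In the upper bounds below we replace $\a$ by its primitive minimal form
$f$, which we normalize as in \ref{normal}.

\begin{theo}
Let $n\ge2$, $H\ge2$ and $R=H^{\theta n}\ge1$. The number of $\a$ of degree
$n$ with $M(\a)\le H$ and $R\le R(\a)<2R$ is
$\ll H^{n+1+\e}R^{-1+720\theta}$.
\label{shell}
\end{theo}

\pf We may assume $\theta\le1$. Take the finite cluster consisting of all
singular points of $f$ with their multiplicities, and the infinite cluster
given by \ref{arch}(iii) for $s=\max(0,\log R_\infty(f))$. We obtain
$J\in{\cal J}$ with $\d(J)=\log R+O(1)$, $f\in J_n$ and $\|f\|\ll H$. By
\ref{ideal} and \ref{family}, each such $J$ accounts for
$$
\ll H^{n+1+\e}\exp\left(-\s(J)-\d(J)+720\,\d(J)^2/A\right)
$$
forms. Now sum over $J$, using \ref{family} again. \qed

\begin{coro}
Let $0\le v\le n-1$. The number of irreducible $f\in V_n$ with $|f|\le H$
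and $|\Disc(f)|\le H^{2n-2-2v}$ is $\ll H^{n+1-v+720v^2/n+\e}$.
\end{coro}

\pf Consider a dyadic range $|f|\asymp H'$. We may assume that
$H'^{\,n+1}\ge H^{n+1-v}$. Then $R_\infty(f)\gg R'=H^v(H'/H)^{n-1}$, and
$1\le R'\le H'^{\,v}$. Repeat the last proof with $H'$ in place of $H$, with
the empty finite cluster, and with $s=\log R'$. Since
$H'^{\,n+1}/R'\le H^{n+1-v}$, the result follows. \qed

\begin{theo}
Let $n\ge10^8$ and $c=10^{-7}$. For all $H,R\ge1$, the number of $\a$ of
degree $n$ with $M(\a)\le H$ and $R(\a)\ge R$ is $\ll H^{n+1}R^{-c}$.
\label{tail}
\end{theo}

\pf We may assume that $1\le\log R\le A$. Put $\kappa=10^{-5}$ and
$s=\min(\frac12\log R,\kappa A)$, so that $s\ge\kappa\log R$. Let $Q$ be the
largest value of $\log Nx$ at a singular closed point of $f$, and $Q=0$ if
there is no such point.

\medskip
{\em Case 1: $Q\le\kappa A$.} We claim that $f\in J_n$ and $\|f\|\ll H$ for
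some $J\in{\cal J}$ with
$$
s-O(1)\le\d(J)\le3\kappa A+O(1).
$$
Either $R_\infty(f)\gg e^s$ or $\ind(f)\ge e^s$. In the first case take the
empty finite cluster and use \ref{arch}(iii). In the second case take an
infinite cluster with $\d(z)=O(1)$ from \ref{arch}(iii). As finite cluster
take the one given by \ref{trunc} if $Q\le s$, and a closed point of norm
$e^Q$ with weight $2$ if $Q>s$. This proves the claim.

For such $J$ we have $20\,\ell(J)^2/A\le\d(J)/8+O(1)$. The factor $H^\e$ in
\ref{ideal} occurs only if $\ell(J)>\frac13\log H$, and then it is
$\ll e^{\d(J)/8}$ for small $\e$. By \ref{family}, the number of forms in
this case is
$$
\ll H^{n+1}\sum_{\d(J)\ge s-O(1)}e^{-\s(J)-3\d(J)/4}
\ll H^{n+1}e^{-s/2}\le H^{n+1}R^{-c}.
$$

\medskip
{\em Case 2: $\kappa A<Q\le0.999A$.} We have
$(1-\sqrt{0.999})^2>2.5c$ and $H^8\le e^{0.8cA}$. Summing \ref{node} over
$O(\log H)$ ranges gives
$\ll H^{n+9}e^{-2.5cA}\le H^{n+1}R^{-c}$.

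\medskip
{\em Case 3: $Q>0.999A$.} By (\ref{noether}) we have $\ind(f)\ge e^Q$, so
$D_{\Q(\a)}\ll H^{0.002n}$. Theorem \ref{smalldisc} gives
$\ll H^{0.7n}\le H^{n+1}R^{-c}$. \qed

\begin{theo}
Let $n\ge10^8$ and $0\le\l<10^{-7}$. Then $0<\Theta(\l)<\infty$ and
$$
N_\l(B)=\Theta(\l)\,B\,(1+o(1)),\qquad B\to\infty .
$$
\end{theo}

\pf If $H_\l(\a)\le B$ and $R\le R(\a)<2R$, then
$M(\a)^{n+1}\le B(2R)^\l$. Summing \ref{tail} over dyadic ranges, we get for
$P\ge1$
\begin{equation}
\#\{\a:\ H_\l(\a)\le B,\ R(\a)\gg P\}\ll BP^{\l-c}.
\label{ui}
\end{equation}
In particular $N_\l(B)\ll B$.

Put $R^{(P)}=\min(R_\infty,P)\prod_{p\le P}\min(R_p,P)$, and let
$N^{(P)}(B)$ be the number of $\a$ with $M^{n+1}\le B\,(R^{(P)})^\l$. We
have $R^{(P)}\le R$, with equality unless $R\gg P$. By (\ref{ui}),
$$
0\le N_\l(B)-N^{(P)}(B)\ll BP^{\l-c}.
$$

The function $\min(R_\infty,P)$ extends to a continuous function on the
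nonzero real forms, homogeneous of degree $0$. The function $\min(R_p,P)$
extends to a locally constant function on the primitive forms over $\Z_p$.
This follows from Krasner's lemma and the boundedness of the discriminants
of \'etale $\Q_p$-algebras of degree $n$. So $N^{(P)}(B)$ is a count of
primitive lattice points, in finitely many residue classes, in dilates of
a bounded star body. Reducible forms contribute $o(B)$, and each pair
$\pm f$ of irreducible forms has $n$ roots. Hence $N^{(P)}(B)/B$ tends to
$$
\Theta_P=\frac n2\int_{M(f)\le1}\min(R_\infty,P)^\l\,df\,
\prod_{p\le P}\int_{f\ {\rm primitive}}\min(R_p,P)^\l\,df\,
\prod_{p>P}(1-p^{-n-1}).
$$
The numbers $\Theta_P$ are positive and increase with $P$. They are bounded
because $N_\l(B)\ll B$, and their limit is $\Theta(\l)$ by monotone
convergence. Let first $B$ and then $P$ tend to infinity. \qed

\begin{thebibliography}{99}

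\bibitem{AGH} T. Anderson, A. Gafni, K. Hughes, R. Lemke Oliver,
D. Lowry-Duda, F. Thorne, J. Wang, R. Zhang, {\em Improved bounds on number
fields of small degree}, Discrete Analysis (2024).

\bibitem{BT} V. Batyrev, Yu. Tschinkel, {\em Manin's conjecture for toric
varieties}, J. Algebraic Geom. {\bf 7} (1998).

\bibitem{BBG} V. Beresnevich, V. Bernik, F. G\"otze, {\em Integral
polynomials with small discriminants and resultants}, Adv. Math.
{\bf 298} (2016).

\bibitem{Be} V. Bernik, {\em Application of the Hausdorff dimension in the
theory of Diophantine approximations}, Acta Arith. {\bf 42} (1983).

\bibitem{BGW} M. Bhargava, B. Gross, X. Wang, {\em A positive proportion of
locally soluble hyperelliptic curves over $\Q$ have no point over any odd
degree extension}, J. Amer. Math. Soc. {\bf 30} (2017).

\bibitem{BST} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne,
J. Tsimerman, Y. Zhao, {\em Bounds on $2$-torsion in class groups of number
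fields and integral points on elliptic curves}, J. Amer. Math. Soc.
{\bf 33} (2020).

\bibitem{BSW} M. Bhargava, A. Shankar, X. Wang, {\em Squarefree values of
polynomial discriminants I}, Invent. Math. {\bf 228} (2022); {\em II},
Forum Math. Pi {\bf 13} (2025).

\bibitem{Ca} J. W. S. Cassels, {\em An introduction to the geometry of
numbers}, Springer, 1959.

\bibitem{Co} J.-M. Couveignes, {\em Enumerating number fields}, Ann. of
Math. {\bf 192} (2020).

\bibitem{DY} R. Darda, T. Yasuda, {\em The Batyrev--Manin conjecture for DM
stacks}, J. Eur. Math. Soc. (online 2024).

\bibitem{ESZ} J. Ellenberg, M. Satriano, D. Zureick-Brown, {\em Heights on
stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math.
Sigma {\bf 11} (2023).

\bibitem{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, {\em Rational points of
bounded height on Fano varieties}, Invent. Math. {\bf 95} (1989).

\bibitem{HSV} W. Ho, A. Shankar, I. Varma, {\em Odd degree number fields
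with odd class number}, Duke Math. J. {\bf 167} (2018).

\bibitem{LT} R. Lemke Oliver, F. Thorne, {\em Upper bounds on number fields
of given degree and bounded discriminant}, Duke Math. J. {\bf 171} (2022).

\bibitem{Li1} J. Lipman, {\em On complete ideals in regular local rings},
in: Algebraic geometry and commutative algebra, vol. I, Kinokuniya, 1988.

\bibitem{Li2} J. Lipman, {\em Proximity inequalities for complete ideals in
two-dimensional regular local rings}, Contemp. Math. {\bf 159} (1994).

\bibitem{MV} D. Masser, J. Vaaler, {\em Counting algebraic numbers with
large height I}, in: Diophantine approximation, Dev. Math. {\bf 16},
Springer, 2008.

\bibitem{Pe} E. Peyre, {\em Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano}, Duke Math. J. {\bf 79} (1995).

\bibitem{Re} I. Reider, {\em Vector bundles of rank $2$ and linear systems
on algebraic surfaces}, Ann. of Math. {\bf 127} (1988).

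\bibitem{Sch} S. Schanuel, {\em Heights in number fields}, Bull. Soc. Math.
France {\bf 107} (1979).

\bibitem{ST} A. Shankar, J. Tsimerman, {\em Heuristics for the asymptotics
of the number of $S_n$-number fields}, J. London Math. Soc. {\bf 107}
(2023).

\bibitem{W1} M. M. Wood, {\em Rings and ideals parameterized by binary
$n$-ic forms}, J. London Math. Soc. {\bf 83} (2011).

\bibitem{W2} M. M. Wood, {\em Parametrization of ideal classes in rings
associated to binary forms}, J. reine angew. Math. {\bf 689} (2014).

\bibitem{Ya} T. Yasuda, {\em Manin's conjecture vs.\ Malle's conjecture},
preprint (2015).

\end{thebibliography}

\end{document}
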